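\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{corollary}[lemma]{{\sc Corollary}}
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\numberwithin{equation}{section}

\def\Gb{{\mathfrak b}}
\def\Gg{{\mathfrak g}}
\def\Gm{{\mathfrak m}}
\def\BC{{\mathbf C}}
\def\BZ{{\mathbf Z}}
\def\bn{{\mathbf n}}
\def\CB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\CE{{\mathcal E}}
\def\CH{{\mathcal H}}
\def\CO{{\mathcal O}}
\def\CP{{\mathcal P}}
\def\CQ{{\mathcal Q}}
\def\CY{{\mathcal Y}}
\def\ad{{\rm ad}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Qmod}{Qmod}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tor}{Tor}

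\begin{document}
\title[Non-commutative deformations of flag manifolds]
{Non-commutative deformations of flag manifolds come from quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $G$ be a semisimple group of adjoint type whose simple factors have rank at least three.
We prove that every formal non-commutative deformation of its flag manifold is the quantized flag manifold of a unique deformation of the Hopf algebra of functions on $G$.
No symmetry of the deformation is assumed.
The theorem holds more generally for the quantized flag manifold over any field and at any parameter $\zeta$, roots of unity included, provided that $\zeta^{(\alpha,\alpha)}\ne-1$ for all roots $\alpha$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\CB$ be the flag manifold of a complex semisimple group $G$ of adjoint type, and let $\Theta$ be its tangent sheaf.
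By Bott \cite{Bo} and Demazure \cite{De} we have
\[
G=\Aut(\CB)^0,\qquad H^1(\CB,\Theta)=0.
\]
Thus the group is recovered from the variety, and neither of them can be deformed in commutative geometry.

Both can be deformed in non-commutative geometry.
For a field $K$ and $\zeta\in K^\times$ we have the Hopf algebra $O_{K,\zeta}(G)$ and the quantized flag manifold $\CB_{K,\zeta}$.
The latter is given, in the manner of Artin-Zhang \cite{AZ}, by an abelian category $\Mod(\CO_{\CB_{K,\zeta}})$ (see Lunts-Rosenberg \cite{LR}, Backelin-Kremnizer \cite{BK}).
For $\zeta=1$ this is the category of quasi-coherent sheaves on the flag variety over $K$.
Tanisaki \cite{T} showed that $\CB_{K,\zeta}$ is glued from affine charts when $\zeta$ is a root of unity, as was known for transcendental $\zeta$.
It is therefore a space in its own right, and one may ask for all its deformations, in the sense of Lowen-Van den Bergh \cite{LV}, without reference to any group.
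Are there deformations which do not come from a quantum group? Does the space remember the quantum group?

The known examples do not suggest a simple answer.
For the projective line the category does not depend on $\zeta$ at all \cite[Section 8]{T}.
For the projective plane and the quadric surface the general deformation is governed by an elliptic curve (Artin-Tate-Van den Bergh \cite{ATV}, Bondal-Polishchuk \cite{BP}, Van den Bergh \cite{V}).
Ohn \cite{O} proposed to study quantum groups by the same methods through data of flag type, and carried this out for the standard quantum $SL_n$.

We answer both questions.
Assume that every simple factor of $G$ has rank at least three, and that $\zeta^{(\alpha,\alpha)}\ne-1$ for all roots $\alpha$.
Our main result (Theorem \ref{thm:main}) says that, over every artinian local $K$-algebra with residue field $K$, taking the flag manifold gives a bijection
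\begin{equation}\label{eq:intro}
\left\{\begin{matrix}\text{deformations of the}\\ \text{Hopf algebra $O_{K,\zeta}(G)$}\end{matrix}\right\}
\longrightarrow
\left\{\begin{matrix}\text{deformations of the abelian}\\ \text{category $\Mod(\CO_{\CB_{K,\zeta}})$}\end{matrix}\right\}
\end{equation}
of isomorphism classes.
For $K=\BC$ and $\zeta=1$ the left side consists of quantum groups in the sense of Drinfeld \cite{Dr}, including those of Belavin-Drinfeld type \cite{BD}.
So a quantum group is the same thing as a non-commutative deformation of the flag manifold.
We also prove the semiclassical counterpart: the Poisson structures on $\CB$ correspond bijectively to the Lie bialgebra structures on the Lie algebra of $G$ (Theorem \ref{thm:Poisson}).
The bijection \eqref{eq:intro} concerns infinitesimal, and hence formal, deformations.
We do not compare distant values of $\zeta$, and we do not treat rank two or the excluded values of $\zeta$.

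By a theorem of De Deken-Lowen \cite{DL} we may replace the category by its anticanonical $\BZ$-algebra.
The obstruction to making a Hopf algebra coact on a given deformation of this algebra lies in a complex of Gerstenhaber-Schack type \cite{GS}; a related complex with fixed Hopf algebra is due to Yau \cite{Y}.
Following the way in which Taillefer \cite{Ta} and Bichon \cite{Bi} compute Gerstenhaber-Schack cohomology, we express its cohomology by extensions of Yetter-Drinfeld modules.
The main point is that the source of these extensions is the augmentation ideal of the quantized coordinate algebra of the Borel subgroup.
The required vanishing then follows from two facts.
The $k$-th syzygies of a Weyl module involve at most $k$ simple roots, while a non-zero dominant weight involves at least three.
And the Serre relations force every derivation of the completed quantum Borel algebra to be inner.
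For $\zeta=1$ the first fact leads to statements on the cohomology of tensor powers of the Borel subalgebra, of the kind studied by Vilonen-Xue \cite{VX}.

\section{Quantized enveloping algebras}
\subsection{}
From now on $G$ is a connected semisimple group with character lattice $X$, not necessarily of adjoint type.
Our conventions are those of \cite{T}.
We write $\alpha_i$ ($i\in I$) for the simple roots, $Q$ for the root lattice, $Q^+$ for its positive cone and $X^+$ for the set of dominant weights.
We set $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$, and denote by $\theta$ the sum of the positive roots.
For $\gamma=\sum m_i\alpha_i$ we set $\supp\gamma=\{i\mid m_i\ne0\}$.

Fix a field $K$ and $\zeta\in K^\times$, and set $\zeta_i=\zeta^{(\alpha_i,\alpha_i)/2}$.
The following conditions are assumed only where they are mentioned.
\begin{itemize}
\item[(A1)] Every simple factor of $G$ has rank at least three.
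\item[(A2)] $\zeta_i^2\ne-1$ for all $i\in I$.
\item[(A3)] $X=Q$.
\end{itemize}
For $\zeta=1$ the condition (A2) means that the characteristic is not two.

Let $U^-=\bigoplus_{\gamma\in Q^+}U^-_{-\gamma}$ be the negative part of Lusztig's divided power algebra $U_{K,\zeta}(\Gg)$.
It is generated by the elements $f_i^{(n)}$.
For $J\subset I$ let $U^-_J$ be the subalgebra generated by those with $i\in J$.
By the integral PBW theorem \cite{L1}, $U^-$ is a free right $U^-_J$-module.

\subsection{}
For $\lambda\in X^+$ let $\Delta_\zeta(\lambda)$ and $\nabla_\zeta(\lambda)$ be the Weyl module and the dual Weyl module.
The dual of $\nabla_\zeta(\lambda)$ is $\Delta_\zeta(\lambda^*)$, where $\lambda^*=-w_0\lambda$.
As an $X$-graded $U^-$-module we have
\begin{equation}\label{eq:Weyl}
\Delta_\zeta(\lambda)=U^-\Big/\sum_{i\in I}N_i,\qquad
N_i=\sum_{n>\langle\lambda,\alpha_i^\vee\rangle}U^-f_i^{(n)},
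\end{equation}
where $1$ is placed in degree $\lambda$.
Each $N_i$ is spanned by a subset of the canonical basis \cite[14.3.2, 14.4.11]{L2}.

\begin{lemma}\label{lem:Tor}
Let $\lambda\in X^+$ and $\gamma\in Q^+$.
If $|\supp\gamma|>k$, then
\[
\Tor_k^{U^-}(K,\Delta_\zeta(\lambda))_{\lambda-\gamma}=0.
\]
\end{lemma}
\begin{proof}
Set $N_J=\bigcap_{j\in J}N_j$ for $J\subset I$, with $N_\emptyset=U^-$.
Consider the \v Cech complex
\[
\cdots\to\bigoplus_{|J|=2}N_J\to\bigoplus_{|J|=1}N_J\to N_\emptyset\to\Delta_\zeta(\lambda)\to0 .
\]
It is a direct sum of complexes indexed by the canonical basis elements $b$.
If $b$ lies in some $N_j$, its summand is the augmented chain complex of the simplex $\{j\mid b\in N_j\}$.
Otherwise it is $K\xrightarrow{1}K$.
Hence the complex is exact, and it suffices to show $\Tor^{U^-}_\bullet(K,N_J)_{\lambda-\gamma}=0$ for $|J|\leqq k$.

For $j\in J$ the left ideal $N_j$ is induced from a left ideal of $U_J^-$.
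Since $U^-$ is free over $U^-_J$, we get $N_J=U^-\otimes_{U^-_J}N'$ for a graded left ideal $N'$ of $U_J^-$.
So $\Tor^{U^-}_\bullet(K,N_J)=\Tor^{U_J^-}_\bullet(K,N')$.
The degree $\lambda-\gamma$ can occur here only if $\supp\gamma\subset J$.
\end{proof}

\subsection{}
Consider the complete topological algebra
\[
\widehat U=\prod_{\lambda\in X,\,\gamma\in Q^+}U^-_{-\gamma}1_\lambda,
\]
where the $1_\lambda$ are orthogonal idempotents and $u1_\lambda=1_{\lambda-\gamma}u$ for $u\in U^-_{-\gamma}$.

\begin{proposition}\label{prop:der}
Assume {\rm(A1), (A2), (A3)}.
The center of $\widehat U$ is $K$, and every continuous derivation of $\widehat U$ is inner.
\end{proposition}
\begin{proof}
A central element commutes with all $1_\lambda$, so it has the form $\sum z(\lambda)1_\lambda$.
Commuting it with $f_i1_\lambda$ we get $z(\lambda-\alpha_i)=z(\lambda)$.
Hence $z$ is constant by (A3).

Let $\partial$ be a continuous derivation.
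The element $u=\sum_\lambda\partial(1_\lambda)1_\lambda$ satisfies $[u,1_\mu]=\partial(1_\mu)$ for all $\mu$.
So we may assume that $\partial$ kills the idempotents.
Then it preserves each $U^-_{-\gamma}1_\lambda$, and in particular
\[
\partial(f_i^{(n)}1_\lambda)=c_{i,n}(\lambda)f_i^{(n)}1_\lambda
\qquad(c_{i,n}(\lambda)\in K).
\]
On a monomial in the $f_i^{(n)}$, multiplied by $1_\lambda$, the derivation acts by the sum of the corresponding scalars.

Let $i$, $j$ be adjacent, set $a=-a_{ij}$, and let $n>a$.
We have
\begin{gather}
\sum_{r=0}^n(-1)^r\zeta_i^{r(a-n+1)}f_i^{(r)}f_jf_i^{(n-r)}=0,\label{eq:Serre}\\
f_i^{(n)}f_j\notin Kf_jf_i^{(n)}.\label{eq:indep}
\end{gather}
The first is the higher Serre relation \cite[7.1.5]{L2}.
For the second let $v$ be the highest weight vector of a Weyl module of the simply connected form, whose highest weight takes the values $n-a$ and $1$ on $\alpha_i^\vee$ and $\alpha_j^\vee$.
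Then $f_i^{(n)}v=0$, whereas $e_je_i^{(n)}f_i^{(n)}f_jv=v$.
Applying $\partial-c$ to \eqref{eq:Serre} and using \eqref{eq:indep} we obtain the following for $c\in K$.
\begin{itemize}
\item[($*$)] If $\partial-c$ kills $f_i^{(r)}f_jf_i^{(n-r)}1_\lambda$ for $0<r<n$, then it kills $f_i^{(n)}f_j1_\lambda$.
\end{itemize}

Take $a=1$ and $n=2$.
By (A2) $f_i^2$ is a non-zero multiple of $f_i^{(2)}$.
So ($*$) shows that the scalars attached to $f_if_if_j1_\lambda$ and to $f_if_jf_i1_\lambda$ are equal, that is,
\begin{equation}\label{eq:closed}
c_{j,1}(\lambda)+c_{i,1}(\lambda-\alpha_j)=c_{i,1}(\lambda)+c_{j,1}(\lambda-\alpha_i).
\end{equation}
For any adjacent pair one of $a_{ij}$, $a_{ji}$ is $-1$.
For a non-adjacent pair \eqref{eq:closed} follows from $f_if_j=f_jf_i$.
Thus \eqref{eq:closed} holds for all $i,j$, and there is a function $z$ on $X$ with $c_{i,1}(\lambda)=z(\lambda-\alpha_i)-z(\lambda)$.
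Subtracting the inner derivation given by $\sum z(\lambda)1_\lambda$ we may assume $c_{i,1}=0$ for all $i$.

Now $c_{i,2}=0$ by (A2).
By (A1) each $i$ has a neighbor $j$, and $-a_{ij}\leqq2$.
Hence ($*$) with $c=0$ gives $c_{i,n}=0$ for $n\geqq3$ by induction on $n$.
By continuity $\partial=0$.
\end{proof}

\section{Induction functor}
\subsection{}
Let $B$ be the negative Borel subgroup.
Set $\CH=O_{K,\zeta}(G)$ and $\CH_B=O_{K,\zeta}(B)$, and let $\pi:\CH\to\CH_B$ be the natural surjection of Hopf algebras \cite[Section 5]{T}.
We use Sweedler's notation without summation signs.
Right comodules over $\CH$ and $\CH_B$ are called $G$-modules and $B$-modules.
The algebra dual to $\CH_B$ is $\widehat U$, and a $B$-module is the same as a locally finite $X$-graded $U^-$-module.
For $\lambda\in X$ let $\chi_\lambda\in\CH_B$ be the group-like element and $K_\lambda$ the one-dimensional $B$-module attached to $\lambda$.

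The induction functor is the cotensor product $\Ind M=M\mathbin{\square}_{\CH_B}\CH$.
Set
\[
A(\lambda)=\Ind K_\lambda=\{h\in\CH\mid\pi(h_{(1)})\otimes h_{(2)}=\chi_\lambda\otimes h\}.
\]
We recall the following from \cite[Section 6]{T}.
We have $A(\lambda)\cong\nabla_\zeta(\lambda)$ for $\lambda\in X^+$, and $A(\lambda)=0$ otherwise.
For a $G$-module $V$ we have $\Ind(M\otimes V)\cong\Ind(M)\otimes V$.
Finally, $R^k\Ind K_\lambda=0$ for $\lambda\in X^+$ and $k>0$; this is the Kempf vanishing theorem of Ryom-Hansen \cite{RH}.
Consequently
\begin{equation}\label{eq:Frob}
\Ext^k_G(V',A(\lambda)\otimes V)\cong\Ext^k_B(V',K_\lambda\otimes V)
\qquad(\lambda\in X^+)
\end{equation}
for $G$-modules $V$, $V'$.
The isomorphism is induced by $\varepsilon:A(\lambda)\to K_\lambda$.
A further standard consequence is that the injective module $\CH$ has a good filtration, in which $\nabla_\zeta(0)$ occurs once (see \cite{APW}, \cite[II.4.20]{J}).
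Thus $\CH/K$ has an exhaustive filtration whose successive quotients are $\nabla_\zeta(\lambda)$ with $\lambda\ne0$.

We need two general remarks on $\Ext_B$.
First, for a vector space $E$ regarded as a trivial module,
\begin{equation}\label{eq:ExtTor}
\Ext^k_B(W,K_\mu\otimes E)\cong\Hom_K(\Tor_k^{U^-}(K,W)_\mu,E).
\end{equation}
Indeed, let $F_\bullet$ be the bar resolution of the right $U^-$-module $K$.
The graded spaces $\Hom(F_k,K_\mu\otimes E)$ have weights in $\mu+Q^+$, so they are locally finite and form an injective resolution.
Second, suppose that $W$ is the union of submodules $0=W_0\subset W_1\subset\cdots$ with $\Ext^k_B(W_{n+1}/W_n,V)=0$ for all $n$.
Then $\Ext^k_B(W,V)=0$ (Eklof's lemma).

\subsection{}
We regard $\CH_B$ as a $B$-module $\CH_B^\ad$ by the adjoint coaction
\[
y\mapsto y_{(2)}\otimes S(y_{(1)})y_{(3)}.
\]
Its weights lie in $Q^+$.
It is the direct sum of $K1$ and the submodule $\CH_B^+=\Ker\varepsilon$.

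\begin{lemma}\label{lem:van}
Assume {\rm(A1), (A3)}.
For any vector space $E$ we have
\[
\Ext^k_B(\CH_B^+,E\otimes(\CH/K))=0\qquad(k\leqq2).
\]
\end{lemma}
\begin{proof}
By Eklof's lemma we may replace $\CH_B^+$ by $K_\gamma$ with $\gamma\in Q^+$.
Since $\Ext^k_B(K_\gamma,-)$ commutes with direct limits, we may then replace the second argument by $\nabla_\zeta(\lambda)$ with $\lambda\ne0$.
By duality and \eqref{eq:ExtTor},
\[
\Ext^k_B(K_\gamma,\nabla_\zeta(\lambda))
\cong\Ext^k_B(\Delta_\zeta(\lambda^*),K_{-\gamma})
\cong\bigl(\Tor_k^{U^-}(K,\Delta_\zeta(\lambda^*))_{-\gamma}\bigr)^*.
\]
The non-zero dominant weight $\lambda^*\in Q^+$ involves all simple roots of some simple factor.
Hence $|\supp(\lambda^*+\gamma)|\geqq3$, and Lemma \ref{lem:Tor} applies.
\end{proof}

\begin{proposition}\label{prop:van}
Assume {\rm(A1), (A2), (A3)}.
For every $G$-module $V$ we have $\Ext^k_B(\CH_B^+,V)=0$ for $k\leqq1$.
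\end{proposition}
\begin{proof}
The groups $\Ext^k_B(\CH_B^\ad,K)$ are computed by the cobar complex $\Hom_K(\CH_B,\CH_B^{\otimes\bullet})$.
Send a cochain $\varphi$ to $y\mapsto y_{(1)}\cdot\varphi(y_{(2)})$, where the dot is the diagonal action.
This is an isomorphism onto the Hochschild complex of the coalgebra $\CH_B$ with coefficients in itself.
So $\Ext^0$ is the center of $\widehat U$, and $\Ext^1$ is the space of continuous derivations of $\widehat U$ modulo inner ones.
By Proposition \ref{prop:der} they are $K$ and $0$.
Removing the summand $K1$ we obtain the assertion for $V=K$.

By \eqref{eq:ExtTor} it holds for every trivial module $E$, and by Lemma \ref{lem:van} for every cofree module $E\otimes\CH$.
Any $V$ embeds in a cofree module.
The long exact sequence gives the assertion first for $k=0$ and then for $k=1$.
\end{proof}

\section{Homogeneous coordinate algebras}
\subsection{}
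Set $A_{mn}=A((n-m)\theta)$ for $m,n\in\BZ$.
The multiplication of $\CH$ gives maps $A_{lm}\otimes A_{mn}\to A_{ln}$, which make
\[
A=\bigoplus_{m\leqq n}A_{mn}
\]
a $\BZ$-algebra, that is, a linear category whose set of objects is $\BZ$.
We call it the anticanonical algebra.
It depends only on the root system and on $(K,\zeta)$, not on $X$.
The comultiplication of $\CH$ restricts to a multiplicative coaction $\delta:A_{mn}\to A_{mn}\otimes\CH$.

For $\bn=(n_0\leqq\dots\leqq n_p)$ we write
\[
A_\bn=A_{n_0n_1}\otimes\dots\otimes A_{n_{p-1}n_p},\qquad|\bn|=(n_p-n_0)\theta,
\]
with $A_\bn=K$ if $p=0$.
Sums and products over $\bn$ are taken with $p$ fixed.

\begin{lemma}\label{lem:rigid}
We have $\Ext_G^k(A_\bn,A(|\bn|))=0$ for $k>0$.
For $k=0$ this space is one-dimensional and is spanned by the multiplication.
\end{lemma}
\begin{proof}
By \eqref{eq:Frob} and \eqref{eq:ExtTor} the space is dual to $\Tor_k^{U^-}(K,A_\bn)_{|\bn|}$.
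The weights of $A_\bn$ lie in $|\bn|-Q^+$, and $|\bn|$ has multiplicity one.
So the normalized bar complex in weight $|\bn|$ is $K$, placed in degree $0$.
The multiplication is non-zero because $\varepsilon$ is multiplicative and does not vanish on any $A_{mn}$ with $m\leqq n$.
\end{proof}

\subsection{}
The regular $B$-module $\CH_B$ is the direct sum of the injective hulls $I(\mu)$ of the $K_\mu$.
We have $\dim I(\mu)_{\mu+\gamma}=\dim U^-_{-\gamma}$.

\begin{lemma}\label{lem:hull}
The module $I(\mu)$ is an increasing union of submodules of the form $K_{k\theta}\otimes V$, where $k\in\BZ$ and $V$ is a finite-dimensional $G$-module.
The same holds with $V\otimes K_{k\theta}$.
\end{lemma}
\begin{proof}
For $k\gg0$ the weight $\lambda=k\theta-\mu$ is dominant.
By \eqref{eq:Weyl} the module $V=\Delta_\zeta(\lambda)^*$ has the $B$-socle $K_{-\lambda}$.
Hence $K_{k\theta}\otimes V$ and $V\otimes K_{k\theta}$ embed in $I(\mu)$.
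Comparing dimensions by \eqref{eq:Weyl}, we see that the image contains $I(\mu)_{\mu+\gamma}$ whenever the height of $\gamma$ is at most $\min_i\langle\lambda,\alpha_i^\vee\rangle$.
So every finite-dimensional subspace lies in the image for large $k$.
\end{proof}

\subsection{}
Let $\CP$ be the bar resolution of the right $\CH$-module $K$.
Thus $\CP_p=\CH^{\otimes p}\otimes\CH$, the face of index $0$ applies $\varepsilon$ to the first factor, and the other faces multiply adjacent factors.
Set
\[
\CQ_p=\bigoplus_{\bn}A_\bn\otimes\CH.
\]
Each summand is a subspace of $\CP_p$, and the $j$-th face maps it to the summand obtained by omitting $n_j$.
This defines a complex $\CQ$ and a chain map $\CQ\to\CP$.
Define an augmentation $\CQ_0=\bigoplus_{n\in\BZ}\CH\to\CH_B$ by $h\mapsto\chi_{n\theta}\pi(h)$ on the $n$-th summand.

\begin{proposition}\label{prop:res}
The complex $\CQ$ is a resolution of $\CH_B$, and $\CQ\to\CP$ lifts $\varepsilon:\CH_B\to K$.
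\end{proposition}
\begin{proof}
The second assertion is clear.
For a $B$-module $M$ set
\[
\Gamma_n(M)=\Ind(K_{-n\theta}\otimes M)\subset M\otimes\CH.
\]
Left multiplication in $\CH$ gives maps $A_{mn}\otimes\Gamma_n(M)\to\Gamma_m(M)$.
With faces as above we obtain a complex $\CQ(M)$ with terms $\bigoplus_\bn A_\bn\otimes\Gamma_{n_p}(M)$.
It is augmented to $M$ by $1\otimes\varepsilon$, and it commutes with direct limits in $M$.

If $M=K_{k\theta}\otimes V$ for a $G$-module $V$, then $\Gamma_n(M)=A_{nk}\otimes V$, compatibly with left multiplication.
The augmented complex is then contractible, a homotopy being given by appending the unit of $A_{kk}$.
By Lemma \ref{lem:hull} the augmented complex is exact for the regular module $M=\CH_B$.
In this case $h\mapsto\chi_{n\theta}\pi(h_{(1)})\otimes h_{(2)}$ is an isomorphism $\CH\to\Gamma_n(M)$.
It identifies $\CQ$ with $\CQ(M)$ as augmented complexes.
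\end{proof}

\section{Yetter-Drinfeld modules}
\subsection{}
Let $\CY$ be the category of $B$-modules $Y$ equipped with a right $\CH$-module structure such that the coaction is given on $y\cdot h$ by
\[
y\cdot h\mapsto y_{(0)}\cdot h_{(2)}\otimes\pi(Sh_{(1)})\,y_{(1)}\,\pi(h_{(3)}).
\]
It is a Grothendieck category.
The trivial module $K$ belongs to $\CY$.
So does $\CH_B^\ad$, with $\CH$ acting by right multiplication, and $\CH_B^+$ is a subobject of it.

For a $B$-module $W$ and an $\CH$-bicomodule $Z$ let $W\boxtimes Z$ be the space $W\otimes Z$ with the coaction
\[
w\otimes z\mapsto w_{(0)}\otimes z_{(0)}\otimes\pi(Sz_{(-1)})\,w_{(1)}\,\pi(z_{(1)}).
\]
Then $W\boxtimes\CH$ belongs to $\CY$ under right multiplication.
The functor $-\boxtimes\CH$ is an exact left adjoint to the forgetful functor, and hence
\begin{equation}\label{eq:free}
\Ext^k_\CY(W\boxtimes\CH,Y)\cong\Ext^k_B(W,Y).
\end{equation}

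\begin{proposition}\label{prop:key}
Assume {\rm(A1), (A2), (A3)}.
Let $Y$ be an object of $\CY$ whose underlying $B$-module is $\CH/K$.
Then $\Ext^k_\CY(\CH_B^+,Y)=0$ for $k\leqq2$.
\end{proposition}
\begin{proof}
Call a $B$-module $W$ negligible if $\Ext^k_B(W,V)=0$ for $k\leqq1$ and all $G$-modules $V$.
We claim that $W\boxtimes\CH$ is negligible if $W$ is.

Simple $G$-modules have a one-dimensional highest weight space, so they are absolutely simple.
Hence $\CH$ has an exhaustive filtration by sub-bicomodules whose successive quotients $Z$ are external tensor products of a finite-dimensional left comodule and a finite-dimensional right comodule.
For such $Z$ we have $W\boxtimes Z\cong L\otimes W\otimes L'$ with finite-dimensional $G$-modules $L$, $L'$.
Moving $L$ and $L'$ to the second argument of $\Ext$ by duality, we see that this module is negligible.
The claim follows from Eklof's lemma.

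By Proposition \ref{prop:van} all the modules $\CH_B^+\boxtimes\CH\boxtimes\dots\boxtimes\CH$ are negligible.
The standard resolution of $\CH_B^+$ attached to the adjunction gives, by \eqref{eq:free}, a spectral sequence
\[
E_1^{p,k}=\Ext^k_B(\CH_B^+\boxtimes\underbrace{\CH\boxtimes\dots\boxtimes\CH}_{p},Y)
\Longrightarrow\Ext^{p+k}_\CY(\CH_B^+,Y).
\]
We have shown $E_1^{p,k}=0$ for $k\leqq1$, and $E_1^{0,2}=0$ by Lemma \ref{lem:van}.
\end{proof}

\subsection{}
For $x=x^1\otimes\dots\otimes x^p\in\CH^{\otimes p}$ we set $[x]=x^1\cdots x^p$, and write $x_{(1)}\otimes x_{(2)}$ for the componentwise coproduct.
Let $\CH^{\otimes p}_\ad$ be the $G$-module given by $x\mapsto x_{(2)}\otimes S[x_{(1)}]\,[x_{(3)}]$.
Then
\[
\CP_p=\CH^{\otimes p}_\ad\boxtimes\CH
\]
is an object of $\CY$, and the faces are morphisms in $\CY$.

For $x\in A_\bn$ we have $\pi[x_{(1)}]\otimes x_{(2)}=\chi_{|\bn|}\otimes x$.
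So $A_\bn$ is a $B$-submodule of $\CH_\ad^{\otimes p}$, isomorphic to $K_{-|\bn|}\otimes A_\bn$, where the last factor carries its usual $G$-module structure.
Therefore
\[
\CQ_p=\bigoplus_\bn(K_{-|\bn|}\otimes A_\bn)\boxtimes\CH.
\]
The augmentation $\CQ_0\to\CH_B^\ad$ is also a morphism in $\CY$, since the $\chi_\lambda$ are group-like.
By Proposition \ref{prop:res} the cone of $\CQ\to\CP$ is quasi-isomorphic to $\CH_B^+[1]$ as a complex in $\CY$.

If the $B$-module underlying $Y\in\CY$ is the restriction of an injective $G$-module, then \eqref{eq:free} and \eqref{eq:Frob} give
\begin{equation}\label{eq:acyclic}
\Ext^k_\CY(\CP_p,Y)=\Ext^k_\CY(\CQ_p,Y)=0\qquad(k>0).
\end{equation}

\section{Deformation complexes}
\subsection{}\label{subsec:GS}
We recall the obstruction theory of \cite{GS}.
Let $E$ be a vector space with an associative product $m$ and a coassociative, multiplicative coproduct $\Delta$.
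No unit or counit is required.
The spaces $\Hom_K(E^{\otimes p},E^{\otimes r})$ for $p,r\geqq1$ form a double complex.
Here $d'$ is the Hochschild differential for the diagonal actions on $E^{\otimes r}$, and
\[
d''F(x)=[x_{(1)}]\otimes F(x_{(2)})+\sum_{j=1}^r(-1)^j\Delta_jF(x)+(-1)^{r+1}F(x_{(1)})\otimes[x_{(2)}],
\]
where $\Delta_j$ applies $\Delta$ to the $j$-th factor.
The total degree is $p+r$, and the total differential is $d=d'+(-1)^pd''$.

In what follows $R$ denotes a commutative artinian local $K$-algebra with maximal ideal $\Gm$ and residue field $K$.
Let $0\ne t\in\Gm$ satisfy $t\Gm=0$.
Suppose that $m$ and $\Delta$ are lifted to $R$-linear maps on $R\otimes E$ which satisfy the three axioms modulo $t$.
Write
\begin{gather*}
(xy)z-x(yz)=t\,o^{3,1}(x,y,z),\qquad
\Delta(xy)-\Delta(x)\Delta(y)=t\,o^{2,2}(x,y),\\
(1\otimes\Delta)\Delta-(\Delta\otimes1)\Delta=t\,o^{1,3}.
\end{gather*}
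The five bracketings of four elements give $d'o^{3,1}=0$.
Expanding $\Delta((xy)z)-\Delta(x(yz))$ gives $d''o^{3,1}=d'o^{2,2}$.
Dually we have $d''o^{1,3}=0$ and $d'o^{1,3}=-d''o^{2,2}$.
So $o=(o^{3,1},o^{2,2},o^{1,3})$ is a $4$-cocycle.
Adding $t\xi$ to $(m,\Delta)$, for a $3$-cochain $\xi$, replaces $o$ by $o-d\xi$.
Conjugating by $1+t\varphi$, for a $2$-cochain $\varphi$, adds $t\,d\varphi$ to $(m,\Delta)$.

\subsection{}
We apply this to $E=\CH\oplus A$.
The product is that of the direct product of algebras.
The coproduct is $\Delta$ on $\CH$ and $\delta$ on $A$.
The three axioms for $E$ say exactly that $\CH$ is a bialgebra and $A$ is a comodule algebra over it, units and counit apart.

For $p,r\geqq0$ set
\[
C_\CH^{p,r}=\Hom_K(\CH^{\otimes p},\CH^{\otimes r}),\qquad
C_A^{p,r}=\prod_\bn\Hom_K(A_\bn,A(|\bn|)\otimes\CH^{\otimes r}).
\]
These are double complexes.
For $C_\CH$ the differentials are as above.
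For $C_A$ the map $d'$ is the Hochschild differential, with $A$ acting through the iterated coaction, and $d''$ is given by the above formula with the first term replaced by $(\delta\otimes1)F(x)$.
Thus $C_A^{p,\bullet}$ is the product of the cobar complexes computing $\Ext_G(A_\bn,A(|\bn|))$.
We have a map of double complexes
\[
\kappa:C_\CH\to C_A,\qquad(\kappa f)(x)=[x_{(1)}]\otimes f(x_{(2)})\quad(x\in A_\bn).
\]

Extending cochains by zero, we regard
\[
D^{p,r}=C_\CH^{p,r}\oplus C_A^{p,r-1}\qquad(p,r\geqq1)
\]
as a subspace of $\Hom_K(E^{\otimes p},E^{\otimes r})$.
It is a subcomplex, with
\[
d'(f,g)=(d'f,d'g),\qquad d''(f,g)=(d''f,\kappa f-d''g).
\]
Let $D_1\subset D$ be the subcomplex defined by $f=0$.
Let $D_2\subset D$ be the subcomplex defined by $g=0$ for $r=1$.
They govern the deformations of the pair $(\CH,A)$ in which $\CH$, respectively the product of $A$, is prescribed.

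\begin{proposition}\label{prop:D}
\begin{itemize}
\item[{\rm(i)}] We have $H^k(D_1)=0$ for $k\geqq3$.
\item[{\rm(ii)}] Under {\rm(A1), (A2), (A3)} we have $H^k(D_2)=0$ for $k\leqq4$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) By Lemma \ref{lem:rigid} the $d''$-cohomology of $C_A^{p,\bullet}$ is $\prod_\bn K$, placed in degree $0$.
On it $d'$ is the coboundary of the nerve of the ordered set $\BZ$, which is contractible.
After removing the column $p=0$ the cohomology is concentrated in $p=1$.
This is degree $2$ of $D_1$.

(ii) The column $p=0$, $r\geqq1$ of $C_\CH$ computes $\Ext^r_G(K,K)$ for $r\geqq1$, because $d''$ vanishes on $C_\CH^{0,0}$.
It is therefore acyclic by Lemma \ref{lem:rigid}, and the same holds for $C_A$.
So we may add these columns to $D_2$.
Then $D_2$ becomes the fiber (the cone shifted by $-1$) of
\begin{equation}\label{eq:kappa}
\kappa:C_\CH^{\geqq0,\geqq1}\to C_A^{\geqq0,\geqq1}.
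\end{equation}

Let $T_r=\CH\otimes\CH^{\otimes r}\otimes\CH$ be the Hopf bimodule with the diagonal actions and with the coactions on the two outer factors.
The alternating sums of coproducts give an exact sequence
$0\to\CH\to T_0\to T_1\to\cdots$
of Hopf bimodules.
The space $Y_r$ of left coinvariants of $T_r$ is a $G$-module, and is an object of $\CY$ under $y\cdot h=S(h_{(1)})yh_{(2)}$.
By the structure theorem for Hopf modules the multiplication gives $\CH\otimes Y_r\cong T_r$, and
\[
0\to K\to Y_0\to Y_1\to\cdots
\]
is exact in $\CY$.
As a $G$-module $Y_r=1\otimes\CH^{\otimes r}\otimes\CH$ is cofree, and $Y_0/K$ is $\CH/K$.

Composition with $\varepsilon\otimes1\otimes\varepsilon$ identifies the space of bicolinear maps $\CH^{\otimes p}\to T_r$ with $C_\CH^{p,r}$.
Composition with $1\otimes1\otimes\varepsilon$ identifies the space of families of right colinear maps
\[
A_\bn\to A(|\bn|)\otimes\CH^{\otimes r}\otimes\CH\subset T_r
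\]
with $C_A^{p,r}$.
In these terms $d'$ is the Hochschild differential with coefficients in $T_r$, the map $d''$ is induced by $T_r\to T_{r+1}$, and $\kappa$ is the restriction from $\CH^{\otimes p}$ to $A_\bn$.

Now write $T_r=\CH\otimes Y_r$.
The subspace displayed above is defined by the left coaction, so it becomes $A(|\bn|)\otimes Y_r$.
The map $e=\varepsilon\otimes1:T_r\to Y_r$ satisfies
\begin{equation}\label{eq:e}
e(hxh')=\varepsilon(h)\,e(x)\cdot h'.
\end{equation}
A left colinear map $F:\CH^{\otimes p}\to T_r$ is recovered from $eF$ by $F(x)=[x_{(1)}]\otimes eF(x_{(2)})$.
It is right colinear if and only if $eF$ is a homomorphism of $G$-modules on $\CH_\ad^{\otimes p}$.
By \eqref{eq:Frob} and \eqref{eq:free}, composition with $e$ therefore gives
\begin{align*}
C_\CH^{p,r}&\cong\Hom_B(\CH^{\otimes p}_\ad,Y_r)=\Hom_\CY(\CP_p,Y_r),\\
C_A^{p,r}&\cong\prod_\bn\Hom_B(A_\bn,K_{|\bn|}\otimes Y_r)=\Hom_\CY(\CQ_p,Y_r).
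\end{align*}
By \eqref{eq:e} the differential $d'$ is induced by those of $\CP$ and $\CQ$.
The map $\kappa$ is induced by $\CQ\to\CP$.

Hence the fiber of \eqref{eq:kappa} is the complex of homomorphisms from the cone of $\CQ\to\CP$ to $Y_1\to Y_2\to\cdots$, where $Y_1$ is in degree one.
These two complexes are quasi-isomorphic to $\CH_B^+[1]$ and $(Y_0/K)[-1]$.
By \eqref{eq:acyclic} we obtain
\[
H^k(D_2)\cong\Ext^{k-2}_\CY(\CH_B^+,Y_0/K).
\]
This vanishes for $k\leqq4$ by Proposition \ref{prop:key}.
\end{proof}

\section{Quantized flag manifolds}
\subsection{}
Let $\Xi$ be a subgroup of $X$ containing $\theta$, and set $A_\Xi=\bigoplus_{\lambda\in\Xi}A(\lambda)$.
A graded left $A_\Xi$-module is called torsion if each element is killed by $A(\lambda)$ for all sufficiently dominant $\lambda\in\Xi$.
Let $\Qmod(A_\Xi)$ be the category of graded modules modulo torsion.
For $G$ simply connected and $\Xi=X$ this is, by definition, $\Mod(\CO_{\CB_{K,\zeta}})$ \cite[Section 8]{T}.
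For $\Xi=\BZ\theta$ graded modules are the same as modules over the $\BZ$-algebra $A$, and we write $\Qmod(A)$.

Let $\CE$ be the category of left $\CH$-modules with a compatible left $\CH_B$-coaction.
Let $\CO(\lambda)\in\CE$ be $\CH$ with the coaction $h\mapsto\pi(h_{(1)})\chi_{-\lambda}\otimes h_{(2)}$.
The following is essentially due to Backelin-Kremnizer \cite{BK}.
We give a proof valid for all $(K,\zeta)$.

\begin{proposition}\label{prop:Serre}
The functor $\CH\otimes_{A_\Xi}(-)$ induces an equivalence $\Qmod(A_\Xi)\cong\CE$.
Moreover,
\begin{equation}\label{eq:ExtO}
\Ext^k_\CE(\CO(\lambda),\CO(\mu))\cong R^k\Ind K_{\mu-\lambda}.
\end{equation}
In particular $\Mod(\CO_{\CB_{K,\zeta}})\cong\Qmod(A)$.
\end{proposition}
\begin{proof}
The functor $M\mapsto\CH\otimes M$ from left $\CH_B$-comodules to $\CE$ is an exact left adjoint to the forgetful functor.
Hence both sides of \eqref{eq:ExtO} are computed by the cobar complex $K_{\mu-\lambda}\otimes\CH_B^{\otimes\bullet}\otimes\CH$.
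For $k=0$ an element of $A(\mu-\lambda)$ acts by right multiplication.

The objects $\CH\otimes M$ with $\dim M<\infty$ generate $\CE$.
By the dual of Lemma \ref{lem:hull}, such an $M$ is a quotient of a sum of comodules $V\otimes K_{k\theta}$, where $V$ is a left $\CH$-comodule.
The object $\CH\otimes V\otimes K_{k\theta}$ is a sum of copies of $\CO(-k\theta)$.
So the $\CO(\lambda)$ with $\lambda\in\Xi$ generate $\CE$.
By the Gabriel-Popescu theorem for a set of generators (see \cite{Lo}), the functor $\CH\otimes_{A_\Xi}(-)$ is exact and identifies $\CE$ with the quotient by its kernel.

It remains to show, for a graded left ideal $J$, that $\CH J=\CH$ if and only if $J$ contains $A(\lambda)$ for all sufficiently dominant $\lambda\in\Xi$.
If $\lambda\in X^+$, choose $a\in A(\lambda)$ with $\varepsilon(a)=1$.
Then $1=S^{-1}(a_{(2)})a_{(1)}\in\CH A(\lambda)$, which gives one implication.
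Conversely, let $\CH J=\CH$.
Finitely many homogeneous elements of $J$ then give a surjection $\bigoplus_j\CO(-\lambda_j)\to\CO(0)$.
Choose a finite-dimensional subcomodule $M$ of the source which maps onto $K1$.
The surjection $\CH\otimes M\to\CO(0)$ factors through $\bigoplus_j\CO(-\lambda_j)$, and its kernel has a finite filtration by objects $\CO(\mu)$.
By \eqref{eq:ExtO} and Kempf vanishing, it remains surjective after applying $\Hom(\CO(-\lambda),-)$ for sufficiently dominant $\lambda$.
Thus $A(\lambda)\subset J$.

The last assertion follows by taking $G$ simply connected and $\Xi=X$, $\BZ\theta$.
\end{proof}

Applying the last step to the left ideal generated by $A(\theta)$, we see also that $A$ is finitely generated.

\subsection{}
A deformation of $\CH$ over $R$ is a Hopf algebra $\CH_R$ over $R$, free as an $R$-module, with an isomorphism $K\otimes_R\CH_R\cong\CH$.
A deformation of $A$ is a $\BZ$-algebra $A_R$ over $R$, with free components, together with an isomorphism $K\otimes_RA_R\cong A$.
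Isomorphisms of deformations are required to be the identity modulo $\Gm$.
By a coaction of $\CH_R$ on $A_R$ we mean a comodule algebra structure which preserves the components and lifts $\delta$.

\begin{theorem}\label{thm:alg}
Assume {\rm(A1), (A2), (A3)}.
\begin{itemize}
\item[{\rm(i)}] For every deformation $\CH_R$ of $\CH$ there is a deformation $A_R$ of $A$ with a coaction of $\CH_R$.
It is unique up to an isomorphism of comodule algebras.
\item[{\rm(ii)}] For every deformation $A_R$ of $A$ there are a deformation $\CH_R$ of $\CH$ and a coaction of $\CH_R$ on $A_R$.
This pair is unique up to a unique isomorphism of $\CH_R$.
\end{itemize}
\end{theorem}

In the situation of (i) we call $\Qmod(A_R)$ the quantized flag manifold of $\CH_R$.

A deformation of a $K$-linear abelian category $\CC$ is a flat $R$-linear abelian category, together with an equivalence between $\CC$ and the subcategory of objects killed by $\Gm$ \cite{LV}.
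We use the following theorem of De Deken-Lowen \cite{DL}.
Let $\CC$ be a Grothendieck category, and let $L_n$ ($n\in\BZ$) be objects whose $\BZ$-algebra $A=\bigoplus_{m\leqq n}\Hom(L_m,L_n)$ is connected and finitely generated.
Suppose that the functors $\Hom(L_n,-)$ induce an equivalence $\CC\cong\Qmod(A)$, and that
\[
\Ext^1(L_m,L_n)=\Ext^2(L_m,L_n)=0\qquad(m\leqq n).
\]
Then $A_R\mapsto\Qmod(A_R)$ is a bijection from the isomorphism classes of deformations of $A$ to the equivalence classes of deformations of $\CC$.

By Proposition \ref{prop:Serre} and Kempf vanishing this applies to $L_n=\CO(n\theta)$.
Hence Theorem \ref{thm:alg} implies our main result.

\begin{theorem}\label{thm:main}
Let $G$ be a semisimple group of adjoint type whose simple factors have rank at least three.
Let $K$ be a field, and let $\zeta\in K^\times$ satisfy $\zeta^{(\alpha,\alpha)}\ne-1$ for all roots $\alpha$.
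For every artinian local $K$-algebra $R$ with residue field $K$, taking the quantized flag manifold is a bijection from the isomorphism classes of deformations of the Hopf algebra $O_{K,\zeta}(G)$ over $R$ to the equivalence classes of deformations of the abelian category $\Mod(\CO_{\CB_{K,\zeta}})$ over $R$.
\end{theorem}

\begin{corollary}
Let $G$ be as above, and let $K$ have characteristic different from two.
Every deformation over $R$ of the category of quasi-coherent sheaves on the flag variety of $G$ over $K$ is the quantized flag manifold of a deformation of the Hopf algebra $K[G]$.
This deformation of $K[G]$ is unique up to isomorphism.
\end{corollary}

Since the isomorphism in Theorem \ref{thm:alg} (ii) is unique, the Hopf algebras obtained over the quotients $R/\Gm^n$ of a complete local ring form a projective system.
So every formal deformation of $A$, for instance over $K[[h]]$, is the anticanonical algebra of a formal deformation of $\CH$.

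\subsection{}
We prove Theorem \ref{thm:alg}.
Choose module isomorphisms $\CH_R\cong R\otimes\CH$ and $A_R\cong R\otimes A$, the latter preserving the components.
A triple consisting of $\CH_R$, $A_R$ and a coaction gives an element
\[
(m,\Delta)\in R\otimes(D^{2,1}\oplus D^{1,2})
\]
which lifts the structure of $E$ and satisfies the three axioms of \ref{subsec:GS}.
Conversely every such element gives a triple.
Indeed, units, the counit and the antipode lift uniquely along the nilpotent ideal $\Gm$.
The identities involving units and the counit hold because an idempotent congruent to the identity is the identity.

We show (ii) by induction on $\dim R$.
For $R=K$ there is nothing to prove.
Otherwise choose $0\ne t\in\Gm$ with $t\Gm=0$.
By induction there is a solution over $R/(t)$.
Lift it to an element $(m,\Delta)$ over $R$ whose component on $A\otimes A$ is the given product of $A_R$.
The obstruction $o$ is a $4$-cocycle of $D$.
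Its component in $C_A^{3,0}$ vanishes since $A_R$ is associative, so it lies in $D_2$.
By Proposition \ref{prop:D} (ii) we have $o=d\xi$ with $\xi\in D_2$.
Then $(m,\Delta)+t\xi$ satisfies the axioms and has the same product on $A_R$.
This proves the existence.

Suppose that we have two solutions.
By induction they are isomorphic modulo $t$.
Lifting the isomorphism to an $R$-linear automorphism of $R\otimes\CH$, we may assume that they agree modulo $t$.
Their difference is then $t$ times a $3$-cocycle of $D_2$.
By $H^3(D_2)=0$ this cocycle is $d\varphi$ for some $\varphi\in D_2^{1,1}=\Hom_K(\CH,\CH)$, and $1+t\varphi$ is an isomorphism between the two solutions.
Finally, an automorphism of a solution is by induction of the form $1+t\varphi$ with $d\varphi=0$.
Since $D_2$ begins in degree two and $H^2(D_2)=0$, we get $\varphi=0$.

The proof of (i) is the same, with $\CH_R$ prescribed and with $D_1$ in place of $D_2$.
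It uses $H^3(D_1)=H^4(D_1)=0$ from Proposition \ref{prop:D} (i).
This finishes the proof of Theorems \ref{thm:alg} and \ref{thm:main}.

\subsection{}
We conclude with the semiclassical statement.
Let $K=\BC$, $\zeta=1$ and $\CB=G/B$, with $G$ adjoint.
The action of $G$ gives maps
\[
\tau_k:\textstyle\bigwedge^k\Gg\to H^0(\CB,\bigwedge^k\Theta),
\]
which respect the Schouten brackets up to sign.
Lie bialgebra structures on $\Gg$ correspond bijectively to the elements $r\in\bigwedge^2\Gg$ for which $[r,r]$ is $G$-invariant \cite{Dr}.

\begin{theorem}\label{thm:Poisson}
Assume {\rm(A1)}.
Then $\tau_2$ is an isomorphism and $\Ker\tau_3=(\bigwedge^3\Gg)^G$.
Hence $r\mapsto\tau_2(r)$ is a bijection from the Lie bialgebra structures on $\Gg$ to the holomorphic Poisson structures on $\CB$.
\end{theorem}
\begin{proof}
For a $B$-module $W$ let $H^k(W)$ be the cohomology of the associated bundle on $\CB$.
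The weights of $S^j\Gb$ lie in $-Q^+$.
So Lemma \ref{lem:Tor} and \eqref{eq:ExtTor} show, as in Lemma \ref{lem:van}, that $H^k(S^j\Gb)$ is a trivial $G$-module for $k\leqq2$.
We have $H^\bullet(\Gb)=0$ by \cite{Bo}.
For $k>0$ the module $\bigwedge^k(\Gg/\Gb)$ has no zero weight, so $H^0(\CB,\bigwedge^k\Theta)^G=0$.

The Koszul resolution
$0\to S^2\Gb\to\Gb\otimes\Gg\to\bigwedge^2\Gg\to\bigwedge^2(\Gg/\Gb)\to0$
gives an exact sequence
\[
0\to H^1(S^2\Gb)\to\textstyle\bigwedge^2\Gg\xrightarrow{\ \tau_2\ }H^0(\CB,\bigwedge^2\Theta)\to H^2(S^2\Gb)\to0.
\]
The outer terms are trivial modules, and the inner terms have no invariants.
Hence the outer terms vanish.

The Koszul resolution of $\bigwedge^3(\Gg/\Gb)$ shows that $\Ker\tau_3$ is filtered by subquotients of
\[
H^0(\Gb)\otimes\textstyle\bigwedge^2\Gg,\qquad H^1(S^2\Gb)\otimes\Gg,\qquad H^2(S^3\Gb).
\]
The first two vanish and the third is trivial.
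So $\Ker\tau_3$ consists of invariants.
It contains all invariants because the target has none.
Thus $\tau_2(r)$ is Poisson if and only if $[r,r]$ is invariant.
\end{proof}

\end{document}
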